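\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,enumitem}
\usepackage[margin=25truemm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Cl}{\operatorname{Cl}}
\newcommand{\Rep}{\operatorname{Rep}}
\newcommand{\Diag}{\operatorname{Diag}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\frk}{\operatorname{frk}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\scrO}{\mathscr{O}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\frkm}{\mathfrak{m}}
\newcommand{\et}{\text{\rm\'et}}
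\newcommand{\piloc}{\pi^{\mathrm{N}}_{\mathrm{loc}}}

\begin{document}

\title[Finite torsors over $F$-regular singularities]{Finite torsors and the fundamental group scheme of an $F$-regular singularity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{fundamental group schemes, purity, $F$-regularity, $F$-signature, splinters}
\subjclass{13A35, 14B05, 14L15}

\begin{abstract}
Let $R$ be a strongly $F$-regular complete local ring with algebraically closed residue field. We show that the failure of purity for finite torsors over $R$ is measured by one finite linearly reductive group scheme, of order at most the reciprocal of the $F$-signature. We also show that $R$ has a finite cover over which torsors under all finite group schemes extend across closed subsets of codimension at least two; this was known for group schemes with solvable identity component. The proofs give a purity criterion for splinters of any characteristic, and a numerical characterization of the reflexive $R$-modules that become free on a finite cover.
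\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

By theorems of Xu \cite{Xu} and Braun \cite{Braun}, the local fundamental group of a complex klt singularity is finite. In characteristic $p$, the role of klt singularities is played by strongly $F$-regular ones. Let $R$ be a strongly $F$-regular complete local ring with algebraically closed coefficient field $k$ and $F$-signature $s(R)$, and put $X=\Spec R$. Carvajal-Rojas, Schwede and Tucker \cite{CST} proved that
\begin{equation}\label{eq:CST}
\#\pi_1^{\et}(X_{\mathrm{reg}})\le 1/s(R),
\end{equation}
and that this group has order prime to $p$. After work of Carvajal-Rojas \cite{CR} and Polstra \cite{Polstra}, Martin \cite{Martin} obtained the companion bound
\begin{equation}\label{eq:Martin}
\#\Cl(R)_{\mathrm{tors}}\le 1/s(R).
\end{equation}

These bounds concern torsors under constant and diagonalizable group schemes over \emph{big} open subsets of $X$, meaning those whose complement has codimension at least two. The corresponding problem for arbitrary finite group schemes was taken up in \cite{CR}, where the goal is a finite cover of $X$ over which every torsor on a big open subset extends. The main theorem of \cite{CR} achieves this for group schemes with solvable identity component. It leaves open the remaining ones, among them the non-abelian simple infinitesimal group schemes, which are not classified when $p=2,3$.

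We solve this problem, and show that \eqref{eq:CST} and \eqref{eq:Martin} come from a single finiteness statement about a group scheme. Call a reflexive $R$-module \emph{essentially finite} if its reflexive pullback to some finite cover is free. The essentially finite modules form an additive tensor category $\calE$. Write $\overline{\calE}$ for the quotient of $\calE$ by its radical, the ideal generated by the non-invertible maps between indecomposable objects.

\begin{thm}\label{thm:main}
Let $R$ be strongly $F$-regular. Then $\overline{\calE}$ is tensor equivalent to the category of representations of a finite linearly reductive $k$-group scheme $\piloc(R)$, with the following properties.
\begin{enumerate}
\item If $R'$ is the ring of functions on the universal \'etale cover of $X_{\mathrm{reg}}$, then
\[
\piloc(R)\simeq\Diag\bigl(\Cl(R')_{\mathrm{tors}}\bigr)\rtimes\pi_1^{\et}(X_{\mathrm{reg}}),
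\qquad |\piloc(R)|\le 1/s(R).
\]
\item Let $G$ be any finite $k$-group scheme. A $G$-torsor $P$ over a big open subset of $X$ determines a homomorphism $\rho_P\colon\piloc(R)\to G$ up to conjugation, and every homomorphism occurs. The torsor extends over $X$ if and only if $\rho_P$ is trivial.
\item The group scheme $G$ is a quotient of $\piloc(R)$ if and only if, for some such $P$, it fixes a closed point of $\Spec\Gamma(P,\scrO_P)$.
\end{enumerate}
\end{thm}

\begin{thm}\label{thm:cover}
Let $R$ be strongly $F$-regular. There is a strongly $F$-regular finite cover $R\subseteq R^\star$ such that every torsor under a finite flat $R^\star$-group scheme over a big open subset of $\Spec R^\star$ extends over $\Spec R^\star$.
\end{thm}

\begin{rem}
On a smooth projective variety, the vector bundles trivialized by a finite cover are the representations of Nori's fundamental group scheme \cite{Nori,BdS}, which explains our notation. The local case requires a modification, because $X$ itself has many $\alpha_p$- and $\mu_p$-torsors. Esnault and Viehweg \cite{EV} pass to the kernel of a homomorphism between fundamental group schemes; see also \cite{LMM}. We pass to the quotient by the radical, and we make no finiteness claim about their kernel.

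The bound in Theorem \ref{thm:main} is sharp. Let $H\subset\GL_d$ be finite, linearly reductive, and act freely in codimension one. Then $R=k[\![x_1,\dots,x_d]\!]^H$ has $s(R)=1/|H|$ by the transformation rule of \cite{CR}. Parts (1) and (3) therefore give $\piloc(R)=H$.
\end{rem}

The proofs use no d\'evissage of $G$. For a $G$-torsor $P$, we study the stabilizer of a closed point of the finite $X$-scheme $\Spec\Gamma(P,\scrO_P)$. This stabilizer is linearly reductive as soon as $R$ is a direct summand of $\Gamma(P,\scrO_P)$, whatever $G$ may be. That observation leads to the following two results, which need less than strong $F$-regularity. The first includes mixed characteristic.

\begin{thm}(cf.\ Theorem \ref{thm:purity})
Let $R$ be a complete local splinter with algebraically closed residue field, and let $U\subseteq\Spec R$ be big. All torsors over $U$ under finite flat $R$-group schemes extend over $\Spec R$ if and only if $\pi_1^{\et}(U)=1$ and $\Pic(U)$ is torsion-free.
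\end{thm}

For a reflexive module $M$ in characteristic $p$, let $M^{[e]}$ be the reflexive hull of its $e$-th Frobenius pullback.

\begin{thm}(cf.\ Theorem \ref{thm:Ftrivial})
Let $R$ be a normal $F$-pure complete local ring with algebraically closed residue field. If $M^{[e]}$ is free for some $e$, then $M$ is a direct sum of reflexive modules of rank one.
\end{thm}

Finiteness comes from counting summands of $F^e_*R$. The count also shows that essential finiteness is a numerical condition. For a reflexive module $M$ of rank $r$, set
\begin{equation}\label{eq:delta}
\delta(M)=\min\bigl\{\ord\det(\beta\alpha)\ :\ R^r\xrightarrow{\ \alpha\ }M\xrightarrow{\ \beta\ }R^r\bigr\},
\end{equation}
where $\ord$ is the order with respect to the maximal ideal. Thus $\delta(M)=0$ exactly when $M$ is free.

\begin{thm}(cf.\ Theorem \ref{thm:numerical})
Let $R$ be strongly $F$-regular. A reflexive module $M$ is essentially finite if and only if $\liminf_e\delta(M^{[e]})/p^e=0$.
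\end{thm}

In \S\ref{sec:global} we apply these results to cones. We deduce that every big open subset of a globally $F$-regular projective variety has finite and linearly reductive Nori fundamental group scheme; see Theorem \ref{thm:global}.

\begin{rem}
Several ingredients have precedents.
\begin{enumerate}
\item The passage from a splitting to exactness of invariants is Doi's theory of total integrals \cite{Doi}; see also \cite{CEPT}. The tameness that a splitting provides for torsors over $F$-regular singularities was already exploited in \cite{CR}.
\item The count in \S\ref{sec:summands} extends the rank one argument of \cite{Martin}. The trace argument that permits this is modelled on one of Benson and Carlson \cite{BC} in modular representation theory.
\end{enumerate}
\end{rem}

\section*{Notation and conventions}

\begin{itemize}[leftmargin=*]
\item The ring $(R,\frkm)$ is a complete normal noetherian local domain of dimension $d\ge1$, with algebraically closed residue field $k$, and $X=\Spec R$. In \S\ref{sec:splinters} the characteristic is arbitrary. From \S\ref{sec:modules} on, $R$ is a $k$-algebra of characteristic $p>0$. Torsors are taken in the fppf topology.

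\item Reflexive modules are finitely generated. We identify them with vector bundles on sufficiently small big open subsets of $X$, and take reflexive hulls of their tensor products and pullbacks. As $R$ is complete, the Krull--Schmidt theorem holds, and an indecomposable module has a local endomorphism ring with residue field $k$.

\item A \emph{finite cover} of $R$ is its normalization $S$ in a finite extension of its fraction field. It is again a complete normal local domain with residue field $k$, and preimages of big open subsets are big. We call $R$ a \emph{splinter} if $R\to S$ splits as a map of $R$-modules for every finite cover $S$.

\item In characteristic $p$, the module $F^e_*R$ is reflexive of rank $p^{ed}$. We call $R$ \emph{$F$-pure} if $R\to F_*R$ splits. Let $\frk(N)$ denote the largest rank of a free summand of $N$, and put $a_e=\frk(F^e_*R)$. The \emph{$F$-signature} $s(R)=\lim a_e/p^{ed}$ exists \cite{Tucker}, and it is positive if and only if $R$ is strongly $F$-regular \cite{AL}. Strongly $F$-regular rings are splinters \cite{HH}, and splinters are $F$-pure.
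\end{itemize}

\section{Finite torsors over splinters}\label{sec:splinters}

Let $G$ be a finite flat $R$-group scheme, $U\subseteq X$ a big open subset, and $\pi\colon P\to U$ a $G$-torsor. Put
\[
A=\Gamma(P,\scrO_P),\qquad Y=\Spec A.
\]
Since $\pi_*\scrO_P$ is a vector bundle, $A$ is a reflexive $R$-module. Hence $Y$ is finite over $X$ and $Y_U=P$. The action of $G$ extends to $Y$, and $A^G=R$.

For a representation $V$ of $G$ on a finite free $R$-module, let
\[
M_V=(A\otimes_RV)^G.
\]
This is the module of sections of the vector bundle on $U$ associated with $P$ and $V$. The construction commutes with tensor products and duals, and $M_{\scrO(G)}\simeq A$.

The torsor $P$ is trivialized by a finite cover. To see this, let $S$ be the normalization of $R$ in the residue field of a generic point of $P$. As $P$ is finite over $U$, that point extends to a morphism $U_S\to P$. In particular there is an $R$-algebra map $A\to S$, so $R\to A$ splits whenever $R$ is a splinter.

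\begin{thm}\label{thm:purity}
Let $R$ be a splinter and $U\subseteq X$ a big open subset. The following are equivalent.
\begin{enumerate}
\item Every torsor over $U$ under a finite flat $R$-group scheme extends over $X$.
\item The group $\pi_1^{\et}(U)$ is trivial and $\Pic(U)$ is torsion-free.
\end{enumerate}
\end{thm}

The main step is the next proposition. Fix a closed point $y\in Y$, and let $D\subseteq G_k$ be its scheme-theoretic stabilizer.

\begin{prop}\label{prop:stabilizer}
Suppose that $R\to A$ splits as a map of $R$-modules. Then:
\begin{enumerate}
\item the functor $N\mapsto N^G$ is exact on $G$-equivariant $A$-modules;
\item the group scheme $D$ is linearly reductive;
\item for every $V$, evaluation at $y$ is a surjection $M_V\to(V\otimes_Rk)^D$.
\end{enumerate}
\end{prop}

\begin{proof}
The splitting gives a retraction of $\scrO_U\to\pi_*\scrO_P$. Its pullback is a $G$-equivariant $\scrO_P$-linear retraction of $\scrO_P\to\pi^*\pi_*\scrO_P$. The isomorphism $P\times_UP\simeq P\times G$ identifies the target with $\scrO_P\otimes_R\scrO(G)$, where $G$ acts diagonally and $\scrO(G)$ is the regular representation. Taking global sections, we obtain an equivariant $A$-linear retraction of
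\[
A\longrightarrow A\otimes_R\scrO(G).
\]
Every equivariant $A$-module $N$ is therefore a direct summand of $N\otimes_R\scrO(G)$, functorially in $N$. We have $(N\otimes_R\scrO(G))^G\simeq N$, again functorially. Thus $N\mapsto N^G$ is a direct summand of an exact functor, which proves (1).

The orbit map $G_k/D\to Y$ is a finite monomorphism, hence a closed immersion. Taking the fibre at $y$ identifies equivariant sheaves on $G_k/D$ with representations of $D$, and carries $G$-invariant sections to $D$-invariant vectors. By (1), the functor of $D$-invariants is exact, which is (2). For (3), apply (1) to the surjection $A\otimes_RV\to\scrO(G_k/D)\otimes_RV$.
\end{proof}

We use two results of Abramovich, Olsson and Vistoli. First, a finite flat linearly reductive group scheme is, locally for the flat topology, a semidirect product of a diagonalizable group scheme with a constant group of invertible order \cite[\S2.3]{AOV}. Second, consider an algebraic stack of finite presentation with finite inertia, and suppose that pushforward of quasi-coherent sheaves to its coarse moduli space is exact. Then, \'etale locally on that space, the stack is the quotient of a finite scheme by a finite flat linearly reductive group scheme \cite[Theorem 3.2]{AOV}.

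\begin{proof}[Proof of Theorem \ref{thm:purity}]
Assume (1). As $X$ is simply connected, the case of constant groups gives $\pi_1^{\et}(U)=1$. A line bundle of order $n$ on $U$ comes from a $\mu_n$-torsor. It therefore extends over $X$ and is trivial.

Now assume (2). We first treat a torsor under a linearly reductive $R$-group scheme $H$. Since $R$ is strictly henselian, $H/H^0$ is constant and $H^0$ is a product of group schemes $\mu_n$. As $\pi_1^{\et}(U)=1$, the torsor reduces to $H^0$. Since $\Pic(U)[n]=0$ and $\Gamma(U,\scrO_U)=R$, Kummer theory gives
\[
H^1(U,\mu_n)=R^\times/R^{\times n}=H^1(X,\mu_n).
\]
Hence the torsor extends.

Let $G$ and $P$ be arbitrary. The stack $[Y/G]$ has finite inertia and coarse moduli space $X$. By Proposition \ref{prop:stabilizer}(1) and the second result above, there is an isomorphism
\[
[Y/G]\simeq[Z/H]
\]
over $X$, with $Z$ finite over $X$ and $H$ linearly reductive. No localization is needed, because $R$ is strictly henselian.

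The restriction of this stack to $U$ is $U$ itself, so $Z_U\to U$ is an $H$-torsor. By the case already treated, it extends to an $H$-torsor $Z'\to X$. We have $\scrO(Z')=\Gamma(Z_U,\scrO)$, so restriction of functions defines an equivariant map $Z'\to Z$. The composite
\[
X=[Z'/H]\longrightarrow[Z/H]\simeq[Y/G]\longrightarrow BG
\]
classifies a $G$-torsor over $X$ that extends $P$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cover}]
The main theorem of \cite{CR} provides a strongly $F$-regular finite cover $R^\star$ with the following property: torsors over big open subsets of $\Spec R^\star$ extend for all finite $k$-group schemes with solvable identity component. This includes constant groups and the $\mu_n$. As in the first paragraph of the preceding proof, every big open subset then satisfies condition (2) of Theorem \ref{thm:purity}. Since $R^\star$ is a splinter, that theorem applies.
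\end{proof}

We record a standard criterion for later use.

\begin{lem}\label{lem:free}
The torsor $P$ extends over $X$ if and only if $A$ is a free $R$-module.
\end{lem}

\begin{proof}
The coordinate ring of an extension is free, and it equals $A$ because $U$ is big. Conversely, suppose that $A$ is free. Then $A\otimes_RA\to A\otimes_R\scrO(G)$ is a map of free $R$-modules that is an isomorphism over $U$. It is therefore an isomorphism, and $Y\to X$ is a torsor.
\end{proof}

\section{Essentially finite modules}\label{sec:modules}

From now on $R$ is a $k$-algebra of characteristic $p$. For a $k$-group scheme and a representation over $k$, we apply the notation of \S\ref{sec:splinters} after base change to $R$. We write $F^e\colon\GL_r\to\GL_r$ for the homomorphism that raises all entries to the power $p^e$.

\begin{thm}\label{thm:Ftrivial}
Let $R$ be $F$-pure, and let $M$ be a reflexive module such that $M^{[e]}$ is free. Then $M$ is a direct sum of reflexive modules of rank one whose classes in $\Cl(R)$ are killed by $p^e$.
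\end{thm}

\begin{proof}
The hypothesis passes to direct summands, so we may assume that $M$ is indecomposable, of rank $r$. We must show that $r=1$.

Choose a big open subset $U$ on which $M$ is locally free, and a basis $\tau$ of $M^{[e]}$. Let $P\to U$ be the scheme of frames $\sigma$ of $M$ with $F^{e*}\sigma=\tau$. It is a torsor under the infinitesimal group scheme $G=\ker(F^e\colon\GL_r\to\GL_r)$, and $M\simeq M_V$ for the standard representation $V$.

The frame $\tau$ defines a point of $P$ over $F^e\colon U\to U$. This gives an $R$-algebra map $A\to F^e_*R$. As $R$ is $F$-pure, $R\to A$ splits, and Proposition \ref{prop:stabilizer} applies.

The stabilizer $D$ is thus infinitesimal and linearly reductive. By Nagata's theorem \cite[IV, \S3, 3.6]{DG}, it is diagonalizable. Hence $\End_D(V)$ is a product of matrix algebras over $k$ whose sizes add up to $r$. On the other hand, Proposition \ref{prop:stabilizer}(3) gives a surjective ring homomorphism
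\[
\End_R(M)=M_{\End(V)}\longrightarrow\End_D(V).
\]
The source is a local ring, so the target is local. This forces $r=1$. The class of $M^{[e]}$ is then $p^e$ times that of $M$, which gives the last assertion.
\end{proof}

The next lemma compares three finiteness conditions. Condition (3) says that $M$ has finite $F$-type in the sense of Dao and Se \cite{DS}, and the implication from (3) to (1) is the argument of Lange and Stuhler \cite{LS}.

\begin{lem}\label{lem:EF}
Let $R$ be a splinter and $M$ a reflexive module. The following are equivalent.
\begin{enumerate}
\item We have $M\simeq M_V$ for some torsor under a finite $k$-group scheme over a big open subset, and some representation $V$.
\item The module $M$ is essentially finite.
\item We have $M^{[a]}\simeq M^{[b]}$ for some $a<b$.
\end{enumerate}
In case (3), $M^{[a]}$ is trivialized by a finite \'etale cover of a big open subset.
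\end{lem}

\begin{proof}
A finite cover that trivializes a torsor trivializes its associated bundles. So (1) implies (2).

Suppose that $M$ has rank $r$ and becomes free over a finite cover $S$. Then every $M^{[e]}$ becomes free over $S$. Since $R\to S$ splits, $M^{[e]}$ is a direct summand of the $R$-module $S^r$. By Krull--Schmidt there are only finitely many such summands up to isomorphism, and (3) follows.

Finally, let $\theta\colon M^{[a]}\to M^{[b]}$ be an isomorphism. Over a big open subset where $M$ is locally free, let $P$ be the scheme of frames $\sigma$ of $M$ with $\theta(F^{a*}\sigma)=F^{b*}\sigma$. The self-map $g\mapsto F^b(g)F^a(g)^{-1}$ of $\GL_r$ is the composite of $F^a$ and a Lang map. It is therefore a torsor under the finite group scheme
\[
G=\{g\in\GL_r: F^a(g)=F^b(g)\}.
\]
Locally on the base, $P$ is the pullback of this torsor along the matrix of $\theta$. Thus $P$ is a $G$-torsor, and $M$ is associated with the standard representation. This proves (1).

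The module $M^{[a]}$ is associated with the representation $g\mapsto F^a(g)$, which factors through the constant group $\GL_r(\mathbb{F}_{p^{b-a}})$. This gives the last assertion.
\end{proof}

\section{Summands of Frobenius pushforwards}\label{sec:summands}

This section bounds the number and the ranks of the indecomposable essentially finite modules. Recall the invariant $\delta$ from \eqref{eq:delta}.

\begin{thm}\label{thm:numerical}
Let $R$ be strongly $F$-regular.
\begin{enumerate}
\item If $M_1,\dots,M_n$ are pairwise non-isomorphic indecomposable essentially finite modules, then $\sum_i\rk(M_i)^2\le1/s(R)$.
\item A reflexive module $M$ is essentially finite if and only if $\liminf_e\delta(M^{[e]})/p^e=0$.
\end{enumerate}
\end{thm}

The proof requires two lemmas and a multiplicity estimate.

\begin{lem}\label{lem:delta}
There is a constant $C$, depending only on $R$, such that the following hold for all nonzero $c\in R$, all $q=p^e$, and all reflexive $N$.
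\begin{enumerate}
\item The ring $R/(\frkm^{[q]}+cR)$ has length at most $C\ord(c)\,q^{d-1}$.
\item We have $\delta(N^{[e]})\le Cq\,\delta(N)$.
\item We have $\delta(N^\vee)=\delta(N)$, and $\delta(N_1)\le\delta(N)$ for every direct summand $N_1$ of $N$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose a subring $R_0=k[\![x_1,\dots,x_d]\!]$ over which $R$ is finite. Let $b\in R_0$ be the norm of $c$, and let $\nu(c)$ be the order of $b$ in $R_0$. The function $\nu$ is a combination, with positive integer coefficients, of the normalized valuations of the fraction field of $R$ lying over the order valuation of $R_0$. These are divisorial valuations centred at $\frkm$. By the theorem of Izumi and Rees \cite{Rees}, such a valuation on a complete local domain is bounded above by a constant multiple of $\ord$. Hence
\[
\ord(c)\le\nu(c)\le C_1\ord(c)
\]
for a constant $C_1$.

After a linear change of the $x_i$, the ring $R_0/(b,x_1^q,\dots,x_{d-1}^q)$ has length $\nu(c)q^{d-1}$, by Weierstrass preparation. Since $b\in cR$ and $R$ is a finite $R_0$-module, this gives (1).

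Pulling back $\alpha$ and $\beta$ by Frobenius replaces $c=\det(\beta\alpha)$ by $c^q$. As $\ord(c^q)\le q\nu(c)\le C_1q\ord(c)$, we obtain (2).

The first part of (3) follows by transposition. For the second, write $N=N_1\oplus N_2$ and choose bases of $N_1$ and $N_2$ over the fraction field. The Laplace expansions of $\det\alpha$ and $\det\beta$ express $\det(\beta\alpha)$ as a sum of terms
\[
\pm\det(\beta_1\alpha_1)\det(\beta_2\alpha_2),
\]
where $\alpha_i,\beta_i$ are maps as in \eqref{eq:delta} for $N_i$. Every term has order at least $\delta(N_1)$.
\end{proof}

For a finite $R$-module $N$, the number $\frk(N)$ is the rank of the pairing $N\times N^\vee\to R\to k$. In particular, $\frk$ is additive in direct sums.

\begin{lem}\label{lem:trace}
Let $M$ and $N$ be reflexive, with $M$ indecomposable. The multiplicity of $M$ as a direct summand of $N$ is at least $\frk\Hom_R(M,N)$.
\end{lem}

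\begin{proof}
By additivity we may assume that $N$ is indecomposable. The pairing $(\phi,\psi)\mapsto\operatorname{tr}(\psi\phi)$ identifies $\Hom(N,M)$ with the dual of $\Hom(M,N)$, as one checks on a big open subset.

Let $u\in\End(M)$ be non-invertible. Then $u$ lies in the radical of the finite $R$-algebra $\End(M)$, so a power of $u$ maps $M$ into $\frkm M$. Hence $u$ satisfies a monic polynomial whose other coefficients lie in $\frkm$. The eigenvalues of $u$ therefore lie in the maximal ideal of a finite cover, and $\operatorname{tr}(u)\in\frkm$.

If $N\not\simeq M$, no composite $\psi\phi$ is invertible, so the pairing vanishes modulo $\frkm$. If $N=M$, its reduction factors in each variable through the residue field $k$ of $\End(M)$, and so has rank at most one.
\end{proof}

\begin{prop}\label{prop:multiplicity}
Let $M$ be an indecomposable reflexive module of rank $r$. Its multiplicity as a direct summand of $F^e_*R$ is at least
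\[
r\bigl(a_e-C\,\delta(M^{[e]})\,p^{e(d-1)}\bigr).
\]
\end{prop}

\begin{proof}
Put $q=p^e$ and $N=(M^{[e]})^\vee$. Adjunction gives $\Hom_R(M,F^e_*R)\simeq F^e_*N$. By Lemma \ref{lem:trace}, it suffices to bound $\frk(F^e_*N)$ from below.

Choose $\alpha,\beta$ realizing $\delta(N)=\delta(M^{[e]})$, and let $c=\det(\beta\alpha)$. Composing $\beta$ with the adjugate of $\beta\alpha$, we obtain maps $R^r\to N\to R^r$ whose composite is multiplication by $c$. Restrict the pairing that computes $\frk(F^e_*N)$ along these maps. The result is the sum of $r$ copies of
\begin{equation}\label{eq:pairing}
F^e_*R\times\Hom_R(F^e_*R,R)\longrightarrow k,\qquad(x,\phi)\longmapsto\phi(F^e_*(cx))\bmod\frkm.
\end{equation}
For $c=1$, the left kernel of \eqref{eq:pairing} is an ideal $I_e\supseteq\frkm^{[q]}$ of colength $a_e$. In general, the rank of \eqref{eq:pairing} is therefore
\[
\operatorname{length}\bigl((cR+I_e)/I_e\bigr)\ \ge\ a_e-\operatorname{length}\bigl(R/(\frkm^{[q]}+cR)\bigr).
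\]
Lemma \ref{lem:delta}(1) finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:numerical}]
Let $N_1,\dots,N_n$ be pairwise non-isomorphic indecomposable reflexive modules. Suppose that $\delta(N_i^{[e]})/p^e\to0$ for all $i$, as $e$ runs through one infinite set. Comparing ranks in Proposition \ref{prop:multiplicity} gives
\[
p^{ed}\ \ge\ \sum_i\rk(N_i)^2\bigl(a_e-o(p^{ed})\bigr)
\]
along this set. In the limit,
\begin{equation}\label{eq:squares}
\sum_i\rk(N_i)^2\le1/s(R).
\end{equation}

If $M$ is essentially finite, then $\delta(M^{[e]})$ is bounded, by Lemma \ref{lem:EF}(3). This proves (1) and one implication of (2).

Conversely, suppose that $\delta(M^{[e]})/p^e\to0$ along an infinite set. Let $N$ be a direct summand of some $M^{[j]}$. By Lemma \ref{lem:delta},
\[
\delta(N^{[e]})\le\delta(M^{[e+j]})\le Cp^j\delta(M^{[e]}).
\]
So \eqref{eq:squares} applies to every finite set of non-isomorphic indecomposable summands of the modules $M^{[j]}$. Only finitely many indecomposables can therefore occur. As the $M^{[j]}$ all have the same rank, two of them are isomorphic. By Lemma \ref{lem:EF}, $M$ is essentially finite.
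\end{proof}

\section{The local fundamental group scheme}\label{sec:group}

Throughout this section, $R$ is strongly $F$-regular. The category $\overline{\calE}$ is semisimple and $k$-linear, and its simple objects are the indecomposable essentially finite modules.

Let $G$ be a finite $k$-group scheme and $P$ a $G$-torsor over a big open subset. We call $P$ \emph{totally ramified} if the stabilizer of a closed point $y\in Y$ is all of $G$. In that case $A$ is local, because the closed points of $Y$ form a single orbit.

\begin{lem}\label{lem:ramified}
Let $P$ be a totally ramified $G$-torsor.
\begin{enumerate}
\item The group scheme $G$ is linearly reductive.
\item A map $M_V\to M_W$ lies in the radical of $\calE$ if and only if its value at $y$ is zero.
\item The functor $\Rep(G)\to\overline{\calE}$, $V\mapsto M_V$, is fully faithful, and $|G|\le1/s(R)$.
\end{enumerate}
\end{lem}

\begin{proof}
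Part (1) is Proposition \ref{prop:stabilizer}(2). A map $M_V\to M_W$ is the same as an equivariant $A$-linear map $A\otimes_kV\to A\otimes_kW$. Evaluation at $y$ gives
\[
\operatorname{ev}\colon\Hom_R(M_V,M_W)\longrightarrow\Hom_G(V,W).
\]
This map respects composition and tensor products, and it is left inverse to the map induced by $V\mapsto M_V$. Since $A$ is local, $\phi$ is an isomorphism if and only if $\operatorname{ev}(\phi)$ is one.

For irreducible $V$ and $W$, Schur's lemma now shows that the kernel of $\operatorname{ev}$ consists exactly of the non-invertible maps. Hence $M_V$ is indecomposable, and $M_V\simeq M_W$ only if $V\simeq W$. By (1), every representation is a sum of irreducible ones. Part (2) and full faithfulness follow.

Finally, the algebra $\scrO(G)^\vee$ is semisimple, so $|G|=\sum(\dim V)^2$, summed over the irreducible representations. As $\rk M_V=\dim V$, the bound follows from Theorem \ref{thm:numerical}(1).
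\end{proof}

It remains to construct a totally ramified torsor from which every essentially finite module arises.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Put $U=X_{\mathrm{reg}}$. The ring of functions on a connected Galois \'etale cover of $U$ is a finite cover of $R$, hence local. Such a cover is therefore totally ramified. Lemma \ref{lem:ramified} thus recovers the theorem of \cite{CST} that $\Gamma=\pi_1^{\et}(U)$ is finite of order prime to $p$.

Let $U'\to U$ be the universal cover and $(R',\frkm')$ its ring of functions. Since $U'\to U$ is \'etale, $F_*\scrO_{U'}$ is the pullback of $F_*\scrO_U$. A Frobenius splitting of $R$ therefore induces one of $R'$, so $R'$ is $F$-pure. Put
\[
T=\Cl(R')_{\mathrm{tors}}=\Pic(U')_{\mathrm{tors}}.
\]
This is a $p$-primary group, because $U'$ is simply connected.

Let $T_0\subseteq T$ be a finite $\Gamma$-stable subgroup, and let $\Delta=\Diag(T_0)$, with its induced $\Gamma$-action. Kummer theory gives a $\Gamma$-equivariant surjection
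\[
H^1(U',\Delta)\longrightarrow\Hom(T_0,\Pic(U'))
\]
of groups killed by a power of $p$. The inclusion of $T_0$ is a $\Gamma$-invariant element of the target. By averaging, it lifts to a $\Gamma$-invariant class, represented by a $\Delta$-torsor $Q\to U'$.

As $U'$ is reduced and $\Delta$ is infinitesimal, $Q$ has no nontrivial automorphisms. Each element of $\Gamma$ therefore lifts uniquely to an automorphism of $Q$ compatible with its action on $\Delta$. By uniqueness, these lifts define an action of $\Gamma$. Thus $Q\to U$ is a torsor under $\Delta\rtimes\Gamma$.

The ring of functions on $Q$ is $B=\bigoplus_{t\in T_0}B_t$, where $B_t$ is a reflexive $R'$-module of rank one and class $t$. For $t\neq0$, the module $B_t$ is not free, so $B_tB_{-t}\subseteq\frkm'$. Hence
\[
\frkm'\oplus\bigoplus_{t\ne0}B_t
\]
is an ideal of $B$ with quotient $k$, and it is stable under $\Delta$ and $\Gamma$. So $Q$ is totally ramified, and Lemma \ref{lem:ramified} gives $|T_0|\,|\Gamma|\le1/s(R)$. Since $T$ is the union of such subgroups $T_0$, it is finite. From now on we take $T_0=T$ and put $\Pi=\Diag(T)\rtimes\Gamma$.

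The torsor $Q$ defines a fully faithful functor $\Rep(\Pi)\to\overline{\calE}$. We claim that it is essentially surjective. Let $M$ be essentially finite, and let $M'$ be its pullback to $R'$. By Lemma \ref{lem:EF}, some $M^{[a]}$ is trivialized by a finite \'etale cover of a big open subset of $U$. That cover extends over $U$ by Zariski--Nagata purity, so $(M')^{[a]}$ is free. By Theorem \ref{thm:Ftrivial}, $M'$ is a direct sum of modules $B_t$.

As an $R$-module, $M$ is a direct summand of $M'$, and hence of a power of $B\simeq M_{\scrO(\Pi)}$. By Krull--Schmidt, $M$ is a sum of modules $M_V$ with $V$ irreducible. This proves the claim.

By Lemma \ref{lem:ramified}(2), the radical of $\calE$ is now the kernel of a tensor functor. The tensor product therefore descends to $\overline{\calE}$, and $\Rep(\Pi)\to\overline{\calE}$ is a tensor equivalence. We set $\piloc(R)=\Pi$. This proves the first assertion and (1).

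For (2), let $P$ be any $G$-torsor over a big open subset. By Lemma \ref{lem:EF}, it defines a tensor functor $\Rep(G)\to\calE$. This functor takes an exact sequence $0\to V'\to V\to V''\to0$ to a split exact sequence. Indeed, Proposition \ref{prop:stabilizer}(1) gives exactness, and it also shows that $\Hom(M_{V''},M_V)\to\End(M_{V''})$ is surjective.

We thus have an exact tensor functor $\Rep(G)\to\overline{\calE}\simeq\Rep(\Pi)$. As $k$ is algebraically closed, any two fibre functors on $\Rep(G)$ are isomorphic. By Tannaka duality \cite[\S\S2--3]{DM}, our functor is restriction along a homomorphism $\rho_P\colon\Pi\to G$, which is unique up to conjugation. A given homomorphism $\rho$ arises from the torsor induced from $Q$ along $\rho$.

By Lemma \ref{lem:free}, $P$ extends if and only if $M_{\scrO(G)}$ is free. This says that $\Pi$ acts trivially on the regular representation of $G$, or equivalently that $\rho_P$ is trivial.

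For (3), suppose that $P$ is totally ramified. By Lemma \ref{lem:ramified}, restriction along $\rho_P$ is a fully faithful functor between semisimple categories. Its image is then closed under subobjects, so $\rho_P$ is faithfully flat \cite[Proposition 2.21]{DM}. Conversely, if $G=\Pi/N$, then $Q/N$ is a $G$-torsor with ring of functions $B^N$. The image of the fixed point of $\Spec B$ is fixed by $G$.
\end{proof}

\section{The fundamental group schemes of globally $F$-regular varieties}\label{sec:global}

Let $Z$ be a normal projective variety over $k$ of positive dimension, and let $L$ be an ample line bundle on $Z$. Assume that $Z$ is \emph{globally $F$-regular}, meaning that $\bigoplus_{n\ge0}H^0(Z,L^n)$ is strongly $F$-regular \cite{Smith}. Let $R$ be the completion of this ring at the vertex. Fix a big open subset $W\subseteq Z$, for example the smooth locus, and a point $w\in W(k)$. Let $\pi^{\mathrm{N}}(W,w)$ be Nori's fundamental group scheme, which classifies pointed torsors under finite $k$-group schemes \cite[Chapter II]{Nori}.

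\begin{thm}\label{thm:global}
With this notation, the following hold.
\begin{enumerate}
\item The group scheme $\pi^{\mathrm{N}}(W,w)$ is finite and linearly reductive, of order at most $1/s(R)$.
\item Let $E$ be a vector bundle on $W$. Suppose that there are integers $n_e\ge0$ with $\liminf_en_e/p^e=0$ such that $F^{e*}E\otimes L^{n_e}$ and $F^{e*}E^\vee\otimes L^{n_e}$ are generically generated by global sections. Then $E$ is associated with a representation of $\pi^{\mathrm{N}}(W,w)$.
\end{enumerate}
\end{thm}

\begin{proof}
The punctured cone over $W$ defines a big open subset of $\Spec R$. By flat base change, the pullback of a vector bundle $E$ on $W$ corresponds to the completion $M(E)$ of the graded module $\bigoplus_{n\in\mathbb{Z}}H^0(W,E\otimes L^n)$.

For (1), let $G$ be a finite quotient of $\pi^{\mathrm{N}}(W,w)$ and $P\to W$ the corresponding pointed torsor. Put $A_n=H^0(P,L^n)$. For $n<0$ we have $A_n=0$, because $P$ is trivialized by a finite normal cover of $W$, on which $L^n$ has no nonzero sections.

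We claim that $A_0=k$. It is a finite $k$-algebra with $A_0^G=k$. The base point of $P$ gives a point of $\Spec A_0$, whose orbit $G/D$ is a closed subscheme with full support. The preimage of this orbit is a $G$-stable closed subscheme of $P$ with full support. It descends to $W$, and so it equals $P$, since $W$ is reduced. Hence $P$ reduces to $D$ as a pointed torsor. This forces $D=G$, so $P\to\Spec A_0$ factors through a $k$-point, and the claim follows.

Thus $\bigoplus_{n>0}A_n$ is a $G$-stable ideal of $\bigoplus_nA_n$ with quotient $k$. The pullback of $P$ to the completed cone is therefore totally ramified. By Lemma \ref{lem:ramified}, $G$ is linearly reductive of order at most $1/s(R)$. This holds for every finite quotient, which proves (1).

For (2), let $r=\rk E$. Choose $r$ generically independent sections of each of the two bundles in the hypothesis. The determinant of their pairing is a nonzero homogeneous element of degree $2rn_e$. Hence $\delta(M(E)^{[e]})\le2rn_e$. By Theorem \ref{thm:numerical} and Lemma \ref{lem:EF}, we have $M(F^{a*}E)\simeq M(F^{b*}E)$ for some $a<b$.

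An indecomposable finitely generated graded module has indecomposable completion, and it is determined by that completion up to a shift \cite[Chapter 15]{Yoshino}. So the indecomposable summands of $F^{a*}E$ and $F^{b*}E$ agree up to twists by powers of $L$.

Let $N$ be a direct summand of some $F^{j*}E$. Both $F^{e*}N\otimes L^{p^jn_e}$ and $F^{e*}N^\vee\otimes L^{p^jn_e}$ are generically generated, so both have nonnegative degree with respect to $L$. Dividing by $p^e$ and passing to the limit along a suitable sequence gives $\deg_LN=0$. The twists are therefore trivial, and $F^{a*}E\simeq F^{b*}E$. The construction with frames in the proof of Lemma \ref{lem:EF}, carried out over $W$, shows that $E$ is associated with a torsor under a finite $k$-group scheme. Choosing a point of this torsor over $w$ completes the proof.
\end{proof}

\end{document}
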